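\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\kMSM}{\kappa_{\mathrm{MSM}}}

\title{Multiplicative Schwarz Methods for Convex Optimization\\ as Martingale Transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines when multilevel multiplicative Schwarz methods, such as the multigrid V-cycle, contract uniformly for uniformly convex and smooth integral functionals.
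We show that the interaction between the levels is, up to a summable error, a nonlinear martingale transform.
Uniform contraction on a class of integrands is then equivalent to a martingale inequality for that class.
We prove the inequality for quadratic, isotropic, and o-minimally definable integrands.
As a result, the standard V-cycle with one Gauss--Seidel step has a level-independent rate for linear elliptic problems with arbitrary bounded measurable coefficients.
The same holds, from every initial guess, for a large class of quasilinear problems.
We also prove that the inequality fails for the class of all uniformly convex and smooth integrands in ten or more variables.
On that class the additive method contracts uniformly and the multiplicative method does not.
\end{abstract}

\noindent\textbf{Key words.} multiplicative Schwarz method, multigrid, convex optimization, rough coefficients, martingale transform

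\noindent\textbf{AMS subject classifications.} 65N55, 65K10, 65N30, 60G42, 90C25

\section{Introduction}
Schwarz methods solve a large problem by corrections from subspaces.
The corrections are computed simultaneously in additive methods and successively in multiplicative ones.
For linear problems both kinds have a well-developed abstract theory~\cite{GO95,Xu92,XZ02}.
For convex optimization, Park~\cite{Park20} identified additive methods as gradient methods and obtained their rates from a stable decomposition, a strengthened convexity condition, and local stability.
That argument does not reach multiplicative methods, and their analysis is the first problem left open in~\cite{Park20}.
If boundedly many colors suffice for the subspaces, the estimates of~\cite{Badea06,TE98,TX02} apply.
If the subspaces are drawn at random, the additive theory carries over~\cite{JPX25}.
Neither approach gives a uniform bound for the most widely used multiplicative method, the multigrid V-cycle, whose order is fixed and whose levels all overlap.

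Consider a finite element discretization with $J$ levels of the problem
\begin{equation}\label{intro}
\min_{v\in H_0^1(\Omega)}\ \int_\Omega \Phi(x,\nabla v)\,dx-\langle f,v\rangle ,
\end{equation}
where $\Phi$ is measurable in $x$, and is $\mu$-strongly convex with an $L$-Lipschitz gradient in its second argument.
The additive multilevel method converges at a rate that depends on $\Phi$ only through $L/\mu$.
To our knowledge, the corresponding statement for the V-cycle has not been established even for $\Phi(x,\xi)=\frac12A(x)\xi\cdot\xi$.
The known level-independent estimates rely on elliptic regularity~\cite{BH83} or on strengthened Cauchy--Schwarz inequalities between the levels, and these require some piecewise smoothness of $A$~\cite{BP93,Xu92,Ys93}.
For bounded measurable $A$, the regularity-free theory of~\cite{BPWX91} gives a bound that deteriorates with $J$.
The comparison theorem of Griebel and Oswald~\cite{GO95} improves it to $1-c/\log^2(J+2)$, and the logarithm cannot be removed from the abstract comparison~\cite{Os94a}.
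Operator-adapted multilevel methods have been designed for rough coefficients~\cite{Owhadi17}, but they do not address the standard cycle.
For nonlinear $\Phi$, the global bounds of Tai and Xu~\cite{TX02} deteriorate polynomially with $J$, and the framework of~\cite{CHW20} takes a nonlinear strengthened Cauchy--Schwarz inequality as a hypothesis.

In this paper, we characterize the classes of integrands on which a multiplicative sweep contracts uniformly.
The starting point is that the gradient of a coarse correction is nearly constant on the support of a much finer basis function, whose gradient has mean zero.
The gradients of the partial sums of the corrections therefore behave like a martingale.
We attach to each class $\cC$ of integrands a \emph{martingale constant} $\cM(\cC)\in[0,\infty]$ and prove the following.
\begin{enumerate}
\item If $\Phi(x,\cdot)\in\cC$ for almost every $x$, then each sweep multiplies the energy error by at most $1-c\mu^2/(L+\cM(\cC))^2$, whatever the number of levels and the initial guess (Theorem~\ref{Thm:MSM}).
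\item The constant $\cM(\cC)$ is finite for quadratic integrands, for isotropic integrands, and for families definable in an o-minimal structure (Theorem~\ref{Thm:classes}).
Hence the V-cycle converges uniformly for bounded measurable coefficients and for the usual strongly monotone quasilinear problems, on uniformly and locally refined meshes (Theorems~\ref{Thm:linear} and~\ref{Thm:nonlinear}).
\item Conversely, the worst-case factor of a standard multigrid sweep is at least $1-L^2/(\cM(\cC)-L)^2$ when $\cM(\cC)>L$ (Theorem~\ref{Thm:converse}).
The class of all uniformly convex and smooth integrands in at least ten variables has $\cM(\cC)=\infty$ (Theorem~\ref{Thm:infinite}).
So the constants that govern the additive method do not suffice to bound the contraction factor of the multiplicative one.
\end{enumerate}

Several of our tools come from elsewhere.
The energy argument in Theorem~\ref{Thm:MSM} follows~\cite{TX02,Xu92}.
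For quadratic integrands, the sum we estimate is a martingale paraproduct~\cite{BB88}, and freezing the low frequencies inside a nonlinearity is the idea behind Bony's paralinearization~\cite{Bony81}.
The constant $\cM(\cC)$ is a scale-invariant relative of the sequential Rademacher complexity of~\cite{RST15}, and we bound it by Dudley's chaining method~\cite{Dudley67}.
The multiscale test function in Theorem~\ref{Thm:infinite} is in the spirit of~\cite{AKT84}.

Section~\ref{Sec:Pre} collects facts on dyadic martingales, and Section~\ref{Sec:Mart} introduces the martingale constant.
The abstract convergence theory is developed in Section~\ref{Sec:MSM}, and its assumptions are verified for finite element hierarchies in Section~\ref{Sec:FE}.
Section~\ref{Sec:App} contains the applications and the converse theorem.
Section~\ref{Sec:Con} discusses what remains open.

\section{Preliminaries}\label{Sec:Pre}
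We regard $Q=(0,1)^d$ as a probability space.
The integral over $Q$ is written $\Ex$, the $L^2(Q)$-norm is $\|\cdot\|$, and the Euclidean and spectral norms are $|\cdot|$.
Let $\cF_0=\{Q\}$, and let $\cF_j$ be obtained by halving every box of $\cF_{j-1}$ in the coordinate direction $j$ modulo $d$.
The boxes of $\cF_j$ have volume $2^{-j}$ and sides comparable to $2^{-j/d}$.
Let $\Pi_j$ denote averaging over these boxes, and put
\[
\Pi_{-1}=0,\qquad \Delta_j=\Pi_j-\Pi_{j-1},\quad j\ge0 .
\]
The $\Delta_j$ are mutually orthogonal projections of $L^2(Q;\R^m)$ whose sum is the identity.

Let $r_j$ equal $1$ on the first half and $-1$ on the second half of each box of $\cF_{j-1}$.
The $r_j$ are independent random signs.
A sequence $(b_j)$ is \emph{predictable} if $b_j$ is a function of $r_1,\dots,r_{j-1}$.
A \emph{dyadic martingale} is a finite sequence $g_0=0,g_1,\dots,g_n$ with $g_j-g_{j-1}=r_jb_j$ for some predictable $(b_j)$.
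Equivalently, $g_j=\Pi_jg$ for a function $g$ of mean zero.
We have $\|g_n\|^2=\sum_j\|g_j-g_{j-1}\|^2$, and Doob's inequality gives
\begin{equation}\label{Doob}
\big\|\max_j|g_j|\big\|\le2\|g_n\| .
\end{equation}
We also need the following standard estimate in the maximum norm $|\cdot|_\infty$.

\begin{lemma}\label{Lem:max}
Every dyadic martingale with values in $\R^K$ satisfies
\[
\Ex|g_n|_\infty^2\le e^2(1+\log K)\sum_{j=1}^n\Ex|g_j-g_{j-1}|_\infty^2 .
\]
\end{lemma}
\begin{proof}
For $p\ge2$, the $\ell^p$-norm satisfies $\frac12(|a+b|_p^2+|a-b|_p^2)\le|a|_p^2+(p-1)|b|_p^2$~\cite{BCL94}.
By induction, $\Ex|g_n|_p^2\le(p-1)\sum_j\Ex|g_j-g_{j-1}|_p^2$.
Take $p=2+\log K$, for which $|a|_\infty\le|a|_p\le e|a|_\infty$.
\end{proof}

For $0<\mu\le L$, let $\cC(\mu,L)$ be the set of differentiable $\varphi\colon\R^m\to\R$ such that $\varphi-\frac\mu2|\cdot|^2$ is convex and $\varphi'$ is $L$-Lipschitz.
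Such functions satisfy
\begin{equation}\label{Bregman}
\frac\mu2|z|^2\le\varphi(\xi+z)-\varphi(\xi)-\varphi'(\xi)\cdot z\le\frac L2|z|^2,\qquad \xi,z\in\R^m .
\end{equation}

\section{Martingale constants}\label{Sec:Mart}
In this section, $\cC$ is a family of functions on $\R^m$ with $L$-Lipschitz gradients, not necessarily convex.
The increments of these gradients form the set
\[
\cD(\cC)=\{\,z\mapsto\varphi'(\xi+z)-\varphi'(\xi)\;:\;\varphi\in\cC,\ \xi\in\R^m\,\}.
\]

\begin{definition}\label{Def:M}
The \emph{martingale constant} $\cM(\cC)\in[0,\infty]$ is the least $M$ such that
\begin{equation}\label{M}
\Ex\sup_{\psi\in\cD(\cC)}\sum_{j=1}^n\psi(g_{j-1})\cdot(h_j-h_{j-1})\le M\|g_n\|\,\|h_n\|
\end{equation}
for all $n$ and all $\R^m$-valued dyadic martingales $g$ and $h$.
\end{definition}

For a fixed $\psi$, the sum in \eqref{M} is a martingale transform of $h$ and has mean zero.
The supremum inside the expectation lets $\psi$ depend on the point $x\in Q$ in an arbitrary way.
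This accounts both for rough coefficients and for the rough gradient of the current iterate.
The definition immediately gives
\begin{equation}\label{subadd}
\cM(\cC_1+\cC_2)\le\cM(\cC_1)+\cM(\cC_2).
\end{equation}

Let $\mathbb B$ be the closed unit ball of $\R^m$.
Let $\cD_1(\cC)$ be the set of rescaled increments $z\mapsto\psi(Rz)/R$ on $\mathbb B$, where $\psi\in\cD(\cC)$ and $R>0$.
We write $\cN(\epsilon)$ for the least number of balls of radius $\epsilon$ in the supremum norm that cover $\cD_1(\cC)$.
The following criterion is proved in Appendix~\ref{App:entropy}.

\begin{theorem}\label{Thm:entropy}
We have $\cM(\cC)\le120\int_0^L\sqrt{1+\log\cN(\epsilon)}\,d\epsilon$.
\end{theorem}

In the next theorem, \emph{definable} means definable in a fixed o-minimal expansion of the real field~\cite{vdD98}.
This includes semialgebraic functions.
It also includes all functions built in finitely many steps from arithmetic operations, powers, $\exp$, $\log$, maxima, minima, and partial minimization~\cite{Wilkie96}.
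The proof is in Appendix~\ref{App:classes}.

\begin{theorem}\label{Thm:classes}
The martingale constant is finite for each of the following families.
\begin{enumerate}
\item[(a)] Quadratic functions $\frac12A\xi\cdot\xi$ with $A$ symmetric and $|A|\le L$.
Here $\cM(\cC)\le5\sqrt m\,L$.
\item[(b)] Isotropic functions $\phi(|B\xi|)$, where $B\in\R^{m\times m}$, $|B|\le1$, $\phi'(0)=0$, and $\phi'$ is $L$-Lipschitz.
Here $\cM(\cC)\le C_mL$, with $C_m$ depending only on $m$.
\item[(c)] Definable families $\{\Psi(a,\cdot):a\in P\}$, where $P\subset\R^n$ and $\Psi\colon P\times\R^m\to\R$ are definable and each $\Psi(a,\cdot)$ has an $L$-Lipschitz gradient.
\item[(d)] All functions with an $L$-Lipschitz derivative, if $m=1$.
\end{enumerate}
\end{theorem}

The Lipschitz bound alone is not enough in general, as we show in Appendix~\ref{App:infinite}.

\begin{theorem}\label{Thm:infinite}
If $m\ge10$ and $\mu<L$, then $\cM(\cC(\mu,L))=\infty$.
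\end{theorem}

\section{Multiplicative Schwarz methods for convex optimization}\label{Sec:MSM}
Let $V$ be a finite-dimensional space and let $\Lambda\colon V\to L^2(Q;\R^m)$ be linear and injective.
We write $\|v\|_V=\|\Lambda v\|$.
The main example is the gradient of a finite element function, extended by zero.
For $f\in V^*$, we consider
\begin{equation}\label{model}
\min_{v\in V}\left\{E(v):=\int_Q\Phi(x,\Lambda v)\,dx-\langle f,v\rangle\right\}.
\end{equation}
We assume that $\Phi$ is measurable in $x$, that $\Phi(\cdot,0)\in L^1$ and $\Phi'(\cdot,0)\in L^2$, and that
\[
\Phi(x,\cdot)\in\cC\subset\cC(\mu,L)\quad\text{for almost every }x .
\]
The prime denotes differentiation in the second argument.
A problem on a subdomain of $Q$ fits this form after $\Phi$ is extended by any member of $\cC$.
The unique minimizer is denoted by $u^*$.

Let $V=V_1+\dots+V_N$, and let $\delta_i(v)=E(v)-\min_{w_i\in V_i}E(v+w_i)$ be the energy that an exact solve in $V_i$ removes.
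Algorithm~\ref{Alg:MSM} requires each local solver to remove a fixed fraction $\sigma\in(0,1]$ of this amount.
Exact solvers have $\sigma=1$.
By \eqref{Bregman}, minimizing $\langle E'(u),w_i\rangle+\frac L2\|w_i\|_V^2$ over $V_i$ is admissible with $\sigma=\mu/L$.

\begin{algorithm}
\caption{Multiplicative Schwarz method for \eqref{model}}\label{Alg:MSM}
\begin{algorithmic}
\STATE Choose $u^{(0)}\in V$.
\FOR{$n=0,1,2,\dots$}
\STATE $u\leftarrow u^{(n)}$
\FOR{$i=1,\dots,N$ (forward sweep) or $i=N,\dots,1$ (backward sweep)}
\STATE Find $s_i\in V_i$ with $E(u)-E(u+s_i)\ge\sigma\delta_i(u)$, and set $u\leftarrow u+s_i$.
\ENDFOR
\STATE $u^{(n+1)}\leftarrow u$
\ENDFOR
\end{algorithmic}
\end{algorithm}

We make three assumptions on the subspaces.
None of them involves $\Phi$.

\begin{assumption}[stable decomposition]\label{Ass:stable}
There is $C_0>0$ such that every $w\in V$ can be written as $w=\sum_iw_i$ with $w_i\in V_i$ and $\sum_i\|w_i\|_V^2\le C_0^2\|w\|_V^2$.
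\end{assumption}

\begin{assumption}[level structure]\label{Ass:level}
Each $V_i$ has a level $k_i\in\{0,1,2,\dots\}$ and a measurable set $\omega_i\subset Q$ outside which $\Lambda w_i$ vanishes for all $w_i\in V_i$.
Put $I_k=\{i:k_i=k\}$.
There are integers $N_c\ge1$ and $\nu\ge0$ such that
\begin{enumerate}
\item[(a)] for each $k$, almost every point lies in at most $N_c$ of the sets $\omega_i$, $i\in I_k$;
\item[(b)] if $i<i'$ and $\omega_i\cap\omega_{i'}$ has positive measure, then $k_i\le k_{i'}+\nu$.
\end{enumerate}
\end{assumption}

Condition (b) says that a forward sweep proceeds from coarse to fine at each point.
Different regions may be processed at different speeds, as they are on locally refined meshes.

\begin{assumption}[scale localization]\label{Ass:scale}
There are $C_1>0$ and $\gamma\in(0,1)$ such that, for all $j,k\ge0$ and $w_i\in V_i$,
\[
\Big\|\Delta_j\sum_{i\in I_k}\Lambda w_i\Big\|\le C_1\gamma^{|j-k|}\Big(\sum_{i\in I_k}\|w_i\|_V^2\Big)^{1/2}.
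\]
\end{assumption}

We set
\[
\Gamma=\sum_{t\in\mathbb Z}\gamma^{|t|/2},\qquad C_*=N_c(2\nu+1)+2C_1^2\Gamma^3 .
\]
The orthogonality of the $\Delta_j$, Assumption~\ref{Ass:scale}, and Young's convolution inequality give
\begin{equation}\label{Bessel}
\Big\|\sum_iw_i\Big\|_V\le C_1\Gamma\Big(\sum_i\|w_i\|_V^2\Big)^{1/2},\qquad w_i\in V_i .
\end{equation}

The next lemma is the core of the analysis.
It identifies the effect of earlier corrections on later residuals with a martingale transform.

\begin{lemma}[martingale transform lemma]\label{Lem:MSM}
Suppose that Assumptions~\ref{Ass:level} and~\ref{Ass:scale} hold.
Let $v\in V$ and $s_i,w_i\in V_i$.
Put $\alpha^2=\sum_i\|s_i\|_V^2$, $\beta^2=\sum_i\|w_i\|_V^2$, and
\[
T=\sum_{i=1}^N\Big\langle E'\Big(v+\sum_{i'<i}s_{i'}\Big)-E'(v),\,w_i\Big\rangle .
\]
Let $g=\sum_i\Lambda s_i$, $h=\sum_i\Lambda w_i$, and $\psi(x,z)=\Phi'(x,\Lambda v(x)+z)-\Phi'(x,\Lambda v(x))$.
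Then
\begin{equation}\label{compare}
\Big|T-\sum_{j\ge1}\int_Q\psi(x,\Pi_{j-1}g)\cdot\Delta_jh\,dx\Big|\le L\big(N_c(2\nu+1)+C_1^2\Gamma^3\big)\alpha\beta .
\end{equation}
Consequently,
\begin{equation}\label{SCS}
|T|\le C_*\big(L+\cM(\cC)\big)\alpha\beta .
\end{equation}
\end{lemma}
\begin{proof}
For each level $k$, put
\[
S_k=\sum_{i\in I_k}\Lambda s_i,\qquad \bar S_k=\sum_{i\in I_k}|\Lambda s_i|,\qquad \alpha_k^2=\sum_{i\in I_k}\|s_i\|_V^2,\qquad S_{<k}=\sum_{l<k}S_l .
\]
Define $W_k$, $\bar W_k$, and $\beta_k$ from the $w_i$ in the same way.
Assumption~\ref{Ass:level}(a) gives $\|\bar S_k\|^2\le N_c\alpha_k^2$ and $\|\bar W_k\|^2\le N_c\beta_k^2$.
Note that $\psi(x,\cdot)$ is $L$-Lipschitz, that $\psi(x,0)=0$, and that
\[
T=\sum_i\int_Q\psi\Big(x,\sum_{i'<i}\Lambda s_{i'}\Big)\cdot\Lambda w_i\,dx .
\]

We first replace the order of the indices by the order of the levels.
Suppose that $\omega_{i'}$ meets $\omega_i$ in a set of positive measure.
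By Assumption~\ref{Ass:level}(b), $k_{i'}<k_i-\nu$ implies $i'<i$, and $k_{i'}>k_i+\nu$ implies $i'>i$.
Hence
\[
\Big|\sum_{i'<i}\Lambda s_{i'}-S_{<k_i}\Big|\le\sum_{|l-k_i|\le\nu}\bar S_l\quad\text{almost everywhere on }\omega_i .
\]
With $T_1=\sum_k\int_Q\psi(x,S_{<k})\cdot W_k\,dx$, we obtain
\begin{equation}\label{step1}
|T-T_1|\le L\sum_{|l-k|\le\nu}\|\bar S_l\|\,\|\bar W_k\|\le LN_c(2\nu+1)\alpha\beta .
\end{equation}

Next, we replace the levels by dyadic scales.
Let $T_2$ be the series in \eqref{compare}.
It converges absolutely, since $\|\Delta_jh\|$ decays geometrically.
We may add the term $j=0$, which vanishes because $\Pi_{-1}=0$.
Expanding $W_k=\sum_j\Delta_jW_k$ gives
\[
T_1-T_2=\sum_{j,k\ge0}\int_Q\big[\psi(x,S_{<k})-\psi(x,\Pi_{j-1}g)\big]\cdot\Delta_jW_k\,dx ,
\]
where
\[
S_{<k}-\Pi_{j-1}g=\sum_{l,n\ge0}\big(\mathbf 1_{l<k}-\mathbf 1_{n<j}\big)\Delta_nS_l .
\]
The coefficient of $\Delta_nS_l$ is nonzero only if $l<k$ and $n\ge j$, or if $l\ge k$ and $n<j$.
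In both cases $|k-l|\le|j-k|+|n-l|$, and so
\[
\gamma^{|j-k|+|n-l|}\le\gamma^{|j-k|/2}\,\gamma^{|n-l|/2}\,\gamma^{|k-l|/2}.
\]
Applying Assumption~\ref{Ass:scale} to $\Delta_nS_l$ and $\Delta_jW_k$ and summing over $j$ and $n$, we get
\begin{equation}\label{step2}
|T_1-T_2|\le LC_1^2\Gamma^2\sum_{k,l}\gamma^{|k-l|/2}\alpha_l\beta_k\le LC_1^2\Gamma^3\alpha\beta .
\end{equation}
Estimates \eqref{step1} and \eqref{step2} prove \eqref{compare}.

It remains to bound $T_2$.
Let $\bar g=\Pi_0g$ and $\tilde\psi(x,z)=\psi(x,\bar g+z)-\psi(x,\bar g)$.
Then $\tilde\psi(x,\cdot)\in\cD(\cC)$ for almost every $x$, and
\[
T_2=\int_Q\psi(x,\bar g)\cdot(h-\Pi_0h)\,dx+\sum_{j\ge1}\int_Q\tilde\psi\big(x,\Pi_{j-1}(g-\bar g)\big)\cdot\Delta_jh\,dx .
\]
The first term is at most $L\|g\|\|h\|$ in absolute value.
Applying \eqref{M} with $\pm h$ bounds every partial sum of the series by $\cM(\cC)\|g\|\|h\|$.
By \eqref{Bessel}, $|T_2|\le(L+\cM(\cC))C_1^2\Gamma^2\alpha\beta$, and \eqref{SCS} follows.
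\end{proof}

We define the \emph{multiplicative Schwarz condition number} by
\begin{equation}\label{kMSM}
\kMSM=\frac{36\,C_0^2C_*^2}{\sigma}\left(\frac{L+\cM(\cC)}{\mu}\right)^2 .
\end{equation}

\begin{theorem}\label{Thm:MSM}
Suppose that Assumptions~\ref{Ass:stable}--\ref{Ass:scale} hold and that $\cM(\cC)<\infty$.
Then every forward or backward sweep of Algorithm~\ref{Alg:MSM} satisfies
\[
E(u^{(n+1)})-E(u^*)\le\left(1-\frac1{1+\kMSM}\right)\big(E(u^{(n)})-E(u^*)\big).
\]
\end{theorem}
\begin{proof}
Let $\epsilon_i$ be the energy removed by the correction $s_i$, and let $D=\sum_i\epsilon_i=E(u^{(n)})-E(u^{(n+1)})$.
Let $y$ be the iterate immediately before or immediately after this correction.
In both cases $\delta_i(y)\le\epsilon_i/\sigma$.
The upper bound in \eqref{Bregman} therefore gives
\begin{equation}\label{residual}
|\langle E'(y),w_i\rangle|\le(2L\epsilon_i/\sigma)^{1/2}\|w_i\|_V,\qquad w_i\in V_i .
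\end{equation}
By the lower bound in \eqref{Bregman}, both iterates lie within $(2\epsilon_i/(\sigma\mu))^{1/2}$ of the minimizer of $E$ on $y+V_i$.
Hence
\begin{equation}\label{size}
\sum_i\|s_i\|_V^2\le\frac{8D}{\sigma\mu}.
\end{equation}

For a forward sweep, put $v=u^{(n)}$ and $\tilde s_i=s_i$.
For a backward sweep, put $v=u^{(n+1)}$ and $\tilde s_i=-s_i$.
Then $y_i=v+\sum_{i'<i}\tilde s_{i'}$ is the iterate immediately before the correction $s_i$ in the first case, and immediately after it in the second.

Let $\zeta=E(v)-E(u^*)$, and decompose $u^*-v=\sum_iw_i$ by Assumption~\ref{Ass:stable}.
Strong convexity gives $\beta^2:=\sum_i\|w_i\|_V^2\le2C_0^2\zeta/\mu$.
Write $C_2=C_*(L+\cM(\cC))$, so that $C_2\ge L\ge\mu$.
By convexity, \eqref{SCS}, \eqref{residual}, and \eqref{size},
\begin{align*}
\zeta&\le-\sum_i\langle E'(v),w_i\rangle=\sum_i\langle E'(y_i)-E'(v),w_i\rangle-\sum_i\langle E'(y_i),w_i\rangle\\
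&\le\left[C_2\Big(\frac{8D}{\sigma\mu}\Big)^{1/2}+\Big(\frac{2LD}{\sigma}\Big)^{1/2}\right]\beta
\le\frac32\,C_2\Big(\frac{8D}{\sigma\mu}\Big)^{1/2}\Big(\frac{2C_0^2\zeta}{\mu}\Big)^{1/2}.
\end{align*}
Thus $\zeta\le\kMSM D$.
Since $E(u^{(n+1)})-E(u^*)\le\zeta$ in both cases, the claim follows.
\end{proof}

\subsection{Relation to the additive and classical theories}\label{Sec:classical}
The martingale constant plays no role in the additive method.
Let $s_i$ minimize $\langle E'(u),w_i\rangle+\frac L2\|w_i\|_V^2$ over $V_i$, and let $\tau=(C_1\Gamma)^{-2}$.
By \eqref{Bregman} and \eqref{Bessel}, the update $u+\tau\sum_is_i$ lowers the energy by at least $\frac{\tau L}2\sum_i\|s_i\|_V^2$.
Assumption~\ref{Ass:stable} gives
\[
L^2\sum_i\|s_i\|_V^2\ge C_0^{-2}\|E'(u)\|_{V^*}^2\ge2\mu C_0^{-2}\big(E(u)-E(u^*)\big).
\]
So the additive method contracts by the factor $1-\tau\mu/(LC_0^2)$ on all of $\cC(\mu,L)$, in line with~\cite{Park20}.

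The classical route to \eqref{SCS} is to bound the interaction of two levels by a quantity that decays geometrically with their distance~\cite{BP93,Xu92,Ys93}.
No such decay holds for rough coefficients.
Take $d=1$, $k\ge2$, and the coefficient $a=1+\frac12r_k$.
Let $v_1,v_k\in H_0^1(0,1)$ have the derivatives $r_1$ and $r_1r_k$.
Then $v_1$ is a hat function of width $1$, and $v_k$ is a sum of disjointly supported hat functions of width $2^{1-k}$.
Both derivatives have norm one, yet $\int_0^1av_1'v_k'\,dx=\frac12$ for every $k$.
Lemma~\ref{Lem:MSM} avoids this obstruction because it applies the coefficient only after the levels have been summed.

\section{Multilevel finite element decomposition}\label{Sec:FE}
Let $\Omega\subset Q$ be a Lipschitz polyhedron, and let $\cT_0,\dots,\cT_J$ be nested, conforming, uniformly shape-regular simplicial meshes of $\Omega$.
Let $V\subset H_0^1(\Omega;\R^{n_0})$ be the space of continuous piecewise linear functions on $\cT_J$.
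We take $\Lambda=\nabla$, so that $m=n_0d$.
The hat function of an interior node $z$ of $\cT_\ell$ is denoted by $\phi_{\ell,z}$.

The first subspace is the whole finite element space on $\cT_0$.
It is followed by the spaces $\R^{n_0}\phi_{\ell,z}$ for $\ell=1,\dots,J$, listed in any order within each $\ell$.
We consider two settings.
\begin{enumerate}
\item[(U)] \emph{Uniform refinement.} The mesh $\cT_\ell$ is quasi-uniform with mesh size comparable to $2^{-\ell}$, and all its interior nodes are used.
\item[(L)] \emph{Local refinement.} The meshes are produced by bisection, and $z$ is used on $\cT_\ell$ only if it is new or $\phi_{\ell,z}\ne\phi_{\ell-1,z}$.
Either $d=2$ and the steps are newest vertex refinements as in~\cite{WC06}, or $d$ is arbitrary and each step is one compatible bisection as in~\cite{CNX12}.
\end{enumerate}
In both settings, Assumption~\ref{Ass:stable} is the known stability of the multilevel nodal decomposition in $H_0^1(\Omega)$, with $C_0$ independent of $J$.
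See~\cite{BY93,Os94b} for (U) and~\cite{CNX12,WC06} for (L).
In the rest of the paper, the constant in $\lesssim$ depends only on $d$, $n_0$, $\Omega$, $\cT_0$, and the regularity constants of the meshes.

\begin{lemma}\label{Lem:FE}
In settings \textup{(U)} and \textup{(L)}, Assumptions~\ref{Ass:level} and~\ref{Ass:scale} hold with $\gamma=2^{-1/(2d)}$ and $N_c,\nu,C_1\lesssim1$.
\end{lemma}
\begin{proof}
Let $\omega_i$ be the support of $V_i$.
Give the coarse space the level $0$, and put $k_i=\lfloor-\log_2|\omega_i|\rfloor$ for the others.
By shape regularity, $\omega_i$ is a union of boundedly many elements, each of diameter comparable to $2^{-k_i/d}$.

Suppose that $i<i'$ and that $\omega_i$ and $\omega_{i'}$ overlap.
Then some element of $\omega_{i'}$ is contained in an element of $\omega_i$.
Hence $|\omega_{i'}|\lesssim|\omega_i|$, which gives Assumption~\ref{Ass:level}(b).

In setting (U), only boundedly many meshes contribute to a given level, which gives Assumption~\ref{Ass:level}(a).
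In setting (L), the listed hat functions are pairwise distinct, because $\phi_{\ell,z}$ decreases pointwise with $\ell$.
A hat function of level $k$ whose support contains $x$ is determined by its node and its elements.
These elements belong to the bisection forest, have volume comparable to $2^{-k}$, and lie within a distance $\lesssim2^{-k/d}$ of $x$.
There are only boundedly many such elements, so (a) holds again.

Now fix $k$ and $w_i\in V_i$ for $i\in I_k$.
Put $W=\sum_i\nabla w_i$, $\bar W=\sum_i|\nabla w_i|$, and $H=2^{-k/d}$.

Let $j\le k$, and let $P$ be a box of $\cF_j$.
We have $\int_P\nabla w_i\,dx=0$ unless $\omega_i$ meets $\partial P$.
The supports that meet $\partial P$ cover a fraction $\lesssim2^{-(k-j)/d}$ of $P$.
By the Cauchy--Schwarz inequality on each box,
\[
\|\Delta_jW\|^2\le\|\Pi_jW\|^2\lesssim2^{-(k-j)/d}\|\bar W\|^2\lesssim2^{-(k-j)/d}\sum_i\|w_i\|_V^2 .
\]

Let $j>k$.
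The function $(I-\Pi_{j-1})\nabla w_i$ vanishes outside the boxes of $\cF_{j-1}$ that meet a face of an element of $\omega_i$.
These boxes have total volume $\lesssim H^{d-1}2^{-j/d}$, and $|\nabla w_i|\lesssim H^{-d/2}\|w_i\|_V$ pointwise.
Hence $\|(I-\Pi_{j-1})\nabla w_i\|^2\lesssim2^{-(j-k)/d}\|w_i\|_V^2$.
The boxes lie within a distance $\lesssim H$ of $\omega_i$.
Such neighborhoods have bounded overlap, by (a) and $|\omega_i|\gtrsim H^d$.
Therefore
\[
\|\Delta_jW\|^2\le\|(I-\Pi_{j-1})W\|^2\lesssim2^{-(j-k)/d}\sum_i\|w_i\|_V^2 .\qedhere
\]
\end{proof}

By Korn's inequality, all three assumptions also hold when $n_0=d$ and $\Lambda$ is the symmetric gradient.

With this decomposition and exact local solvers, a backward sweep is the Galerkin V-cycle with one Gauss--Seidel presmoothing step.
A forward sweep is the V-cycle with one postsmoothing step~\cite{TX02,Xu92}.
The symmetric V-cycle, the W-cycle, and the F-cycle each contain such a sweep, and their other steps do not increase the energy.
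The bounds below therefore apply to them as well.
A fixed number of additional smoothing steps is covered by listing subspaces repeatedly.

\section{Applications}\label{Sec:App}
Unless stated otherwise, the meshes are as in setting (U) or (L), and $c$ denotes a constant with $c\gtrsim1$.

\subsection{Linear problems with rough coefficients}
Theorem~\ref{Thm:MSM}, Theorem~\ref{Thm:classes}(a), and Lemma~\ref{Lem:FE} give the following result.
It covers scalar equations and systems.

\begin{theorem}\label{Thm:linear}
Let $A(x)$ be a measurable symmetric matrix field with eigenvalues in $[\mu,L]$, and let $\|v\|_A^2=\int_\Omega A\nabla v\cdot\nabla v\,dx$.
Let $\mathcal E$ be the error propagation operator of the V-cycle with one Gauss--Seidel presmoothing step or one postsmoothing step.
Then
\[
\|\mathcal E\|_A^2\le1-c\,(\mu/L)^2 .
\]
In particular, the symmetric V-cycle has contraction number at most $1-c(\mu/L)^2$.
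\end{theorem}

No smoothness of $A$, alignment of its jumps with the meshes, scale separation, or elliptic regularity is needed.

\subsection{Nonlinear elliptic problems}
In the same way, Theorem~\ref{Thm:classes} and \eqref{subadd} yield global uniform convergence of the nonlinear V-cycle.

\begin{theorem}\label{Thm:nonlinear}
In \eqref{intro}, suppose that $\Phi(x,\cdot)\in\cC(\mu,L)$ for almost every $x$.
Suppose also that $\Phi$ is a finite sum of terms of the forms
\[
\phi(x,|B(x)\xi|)\qquad\text{and}\qquad\Psi(a(x),\xi),
\]
where $\phi(x,\cdot)$, $B(x)$, and $\Psi$ are as in Theorem~\ref{Thm:classes}(b,c), and the dependence on $x$ is measurable.
Then there is $\rho<1$ such that Algorithm~\ref{Alg:MSM} satisfies
\[
E(u^{(n)})-E(u^*)\le\rho^n\big(E(u^{(0)})-E(u^*)\big),\qquad n\ge0 .
\]
The factor $\rho$ is independent of $J$, $f$, $u^{(0)}$, and the measurable data $\phi$, $B$, and $a$.
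For a single isotropic term, one can take $\rho=1-c\sigma(\mu/L)^2$.
\end{theorem}

The isotropic case contains every equation
\[
-\operatorname{div}\big(\lambda(x,|\nabla u|)\nabla u\big)=f
\]
for which the difference quotients of $t\mapsto\lambda(x,t)t$ lie in $[\mu,L]$.
This is the standard setting of strongly monotone quasilinear problems, and $\lambda$ need not be differentiable.
The definable case, with the symmetric gradient in place of $\nabla$, contains a time step of elastoplasticity with linear hardening and the von Mises yield condition.
There, eliminating the plastic strain gives an integrand that is semialgebraic in the strain and the material parameters.

\subsection{Newton--multigrid methods}
In the nonlinear V-cycle, coarse corrections require integration on the finest mesh.
A cheaper alternative is to freeze the coefficients and apply one linear V-cycle, which has linear cost in setting (U).
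The frozen coefficients depend on the gradient of the iterate, so only their bounds are known a priori.
Theorem~\ref{Thm:linear} needs nothing more.

\begin{corollary}\label{Cor:Newton}
Let $\Phi(x,\cdot)\in\cC(\mu,L)$, with no condition on the martingale constant.
For each $n$, let $A_n$ be a measurable symmetric matrix field with eigenvalues in $[\mu,L]$, for example the Hessian of $\Phi$ at $\nabla u^{(n)}$.
Let $B_n$ be the symmetric V-cycle preconditioner for $A_n$, and put
\[
u^{(n+1)}=u^{(n)}-t_nB_nE'(u^{(n)}),
\]
with $t_n=\mu/L$ or with an exact line search.
Then each step multiplies the energy error by at most $1-c(\mu/L)^4$.
\end{corollary}
\begin{proof}
Let $\mathcal A\colon V\to V^*$ be the operator with coefficient $A_n$, and let $r=E'(u^{(n)})$.
Since $I-B_n\mathcal A=\mathcal E^*\mathcal E$, Theorem~\ref{Thm:linear} gives $c(\mu/L)^2\mathcal A^{-1}\le B_n\le\mathcal A^{-1}$.
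The upper bound implies $\mu\|B_nr\|_V^2\le\langle r,B_nr\rangle$.
By \eqref{Bregman}, the step $t_n=\mu/L$ therefore removes at least $\frac\mu{2L}\langle r,B_nr\rangle$ of the energy.
It remains to use the lower bound and $\langle r,\mathcal A^{-1}r\rangle\ge\frac{2\mu}L(E(u^{(n)})-E(u^*))$.
\end{proof}

\subsection{Necessity of the martingale inequality}
We now show that the quadratic dependence on $\cM(\cC)$ in \eqref{kMSM} cannot be improved.
Let $\Omega=(0,1)$ and $n_0=m$, and let $\cT_k=\cF_k$ be the uniform mesh of size $2^{-k}$.
The \emph{standard sweep} is the forward sweep with exact local solvers and red--black ordering: on each mesh, the new nodes are relaxed before the old ones.
We assume that $\cC$ is invariant under translations $\varphi\mapsto\varphi(\xi+\cdot)$.
Closing a family under translations does not change its martingale constant.

\begin{theorem}\label{Thm:converse}
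Let $\cC\subset\cC(\mu,L)$ be translation invariant, and let $L<M<\cM(\cC)$.
Then there are $J$, $f$, and an integrand with $\Phi(x,\cdot)\in\cC$ for which the standard sweep from $u^{(0)}=0$ satisfies
\[
E(u^{(1)})-E(u^*)\ge\left(1-\frac{L^2}{(M-L)^2}\right)\big(E(u^{(0)})-E(u^*)\big)>0 .
\]
\end{theorem}
\begin{proof}
We choose the load so that the sweep follows a martingale that violates \eqref{M}.

Take $M'\in(M,\cM(\cC))$.
By Definition~\ref{Def:M}, there are dyadic martingales $g$ and $h$, driven by signs $\varepsilon=(\varepsilon_1,\dots,\varepsilon_n)$, and functions $\varphi_\varepsilon\in\cC$ such that $\|g_n\|=\|h_n\|=1$ and
\[
\Ex\sum_{t=1}^n\psi_\varepsilon(g_{t-1})\cdot(h_t-h_{t-1})\ge M',\qquad \psi_\varepsilon=\varphi_\varepsilon'-\varphi_\varepsilon'(0).
\]
Let $\Psi_\varepsilon$ be the primitive of $\psi_\varepsilon$ with $\Psi_\varepsilon(0)=0$.
Let $\Ex_t$ denote conditional expectation given $\varepsilon_1,\dots,\varepsilon_t$, and define
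\[
p=\sum_{t=1}^n(\Ex_t-\Ex_{t-1})\psi_\varepsilon(g_t),\qquad q_t=\psi_\varepsilon(g_t)-p .
\]
By construction,
\begin{equation}\label{stationary}
\Ex_tq_t=\Ex_{t-1}q_t,\qquad 1\le t\le n .
\end{equation}

For a large integer $K$, we realize the signs on $(0,1)$ as $\varepsilon_t=r_{tK}$.
We take
\[
J=nK,\qquad \Phi(x,\cdot)=\varphi_{\varepsilon(x)},\qquad \langle f,v\rangle=\int_0^1\big(p+\varphi_\varepsilon'(0)\big)\cdot v'\,dx .
\]
Up to an additive constant, $E(v)=e(v')$, where $e(z)=\Ex[\Psi_\varepsilon(z)-p\cdot z]$.

\emph{The initial error is large.}
Since $\psi_\varepsilon$ is $L$-Lipschitz,
\[
\Ex[p\cdot h_n]=\sum_t\Ex\big[\psi_\varepsilon(g_t)\cdot(h_t-h_{t-1})\big]\ge M'-L .
\]
The function $h_n$ is piecewise constant on $\cT_J$ and has mean zero, so it is the derivative of an element of $V$.
For $\lambda>0$ we have $e(\lambda h_n)\le\frac L2\lambda^2-\lambda(M'-L)$.
Minimizing over $\lambda$ gives
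\begin{equation}\label{initial}
E(0)-E(u^*)\ge\frac{(M'-L)^2}{2L}.
\end{equation}

\emph{The path $g$ gains little.}
By \eqref{stationary}, $\Ex[q_t\cdot(g_t-g_{t-1})]=0$.
Hence \eqref{Bregman} gives $e(g_{t-1})-e(g_t)\le\frac L2\|g_t-g_{t-1}\|^2$.
Summation yields $e(g_n)\ge-L/2$.

\emph{The sweep follows $g$ outside a small set.}
Put $t(k)=\lfloor k/K\rfloor$.
Let $Z_t$ be the set of interior nodes of $\cT_{(t-1)K}$ for $t\ge1$, and let $Z_0=\emptyset$.
Fix $k\ge1$ and $t=t(k)$.
The signs $\varepsilon_1,\dots,\varepsilon_t$ are constant on the cells of $\cT_k$, and the others are independent of $r_1,\dots,r_k$.
Thus $\Pi_kq_t=\Ex_tq_t$.
By \eqref{stationary}, this function can jump only at points of $Z_t$.

The residual at a node of $\cT_k$ is the difference between the averages of the flux $\psi_\varepsilon(v')-p$ on the two adjacent cells.
So if $v'=g_t$ on these two cells and the node is not in $Z_t$, then $v$ solves the local problem at that node.

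We construct sets $X_k$, each a union of closed cells of $\cT_k$, such that the derivative of the iterate equals $g_{t(k)}$ outside $X_k$ once $\cT_k$ has been processed.
We start with $X_0=\emptyset$.

Consider a cell of $\cT_{k-1}$ that is not contained in $X_{k-1}$.
On this cell, $g_{t(k)}-g_{t(k-1)}$ is the derivative of a vector multiple of the hat function at the midpoint.
The midpoint is not in $Z_{t(k)}$.
By uniqueness of the local minimizer, relaxing it produces exactly $g_{t(k)}$ on the cell.

The hat functions of the old nodes do not overlap one another.
Relaxing an old node therefore changes nothing unless the node lies in $X_{k-1}\cup Z_{t(k)}$.
So we may take $X_k$ to be the closed $2^{-k}$-neighborhood of $X_{k-1}\cup Z_{t(k)}$ in $[0,1]$.

The set $Z_t$ first enters at $k=tK$, and it has fewer than $2^{(t-1)K}$ points.
Hence $X_J$ lies in the union over $t$ of the $2^{1-tK}$-neighborhoods of $Z_t$, and $|X_J|\le4n2^{-K}$.
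On $X_J$, the energy density is at least $-|p|^2/(2\mu)$.
This bound and the energy density of $g_n$ take finitely many values, which do not depend on $K$.
Therefore
\[
E(u^{(1)})-E(0)\ge e(g_n)-o(1)\ge-\frac L2-o(1)\quad\text{as }K\to\infty .
\]
Since $M<M'$, this estimate and \eqref{initial} prove the theorem for large $K$.
\end{proof}

Let $\rho(\cC)$ be the supremum of the energy contraction factor of the standard sweep over all $J$, all loads, all initial guesses, and all integrands with $\Phi(x,\cdot)\in\cC$.
Theorems~\ref{Thm:infinite}, \ref{Thm:MSM}, and~\ref{Thm:converse} give the following characterization.

\begin{corollary}\label{Cor:iff}
For every translation-invariant family $\cC\subset\cC(\mu,L)$,
\[
\left(\frac{\cM(\cC)}L-1\right)_+^2\le\frac1{1-\rho(\cC)}\lesssim\left(\frac{L+\cM(\cC)}\mu\right)^2 .
\]
Thus $\rho(\cC)<1$ if and only if $\cM(\cC)<\infty$.
In particular, $\rho(\cC(\mu,L))=1$ whenever $m\ge10$ and $\mu<L$.
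\end{corollary}

By Section~\ref{Sec:classical}, the additive method on the same subspaces contracts uniformly on all of $\cC(\mu,L)$.

\section{Conclusion}\label{Sec:Con}
For uniformly convex and smooth integral functionals, one quantity separates the multiplicative multilevel theory from the additive one, namely the martingale constant of the class of integrands.
It is finite for quadratic, isotropic, and definable integrands.
For these, the standard V-cycle converges at a level-independent rate with no regularity in the space variable.
It is infinite for general integrands in sufficiently many variables, and then uniform contraction fails.

Some questions remain.
Our lower bound concerns a single forward sweep for systems in one space dimension.
It does not address the asymptotic rate, the symmetric cycle, or scalar equations in higher dimensions.
We have not determined whether $\cM(\cC(\mu,L))$ is finite for $2\le m\le9$.
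Finally, our upper bounds depend on $L/\mu$, so they do not cover the degenerate and nonsmooth problems treated in~\cite{Park20}.

\appendix
\section{Technical proofs}
This appendix proves the theorems of Section~\ref{Sec:Mart}.
We abbreviate $\cD=\cD(\cC)$ and $\cD_1=\cD_1(\cC)$.

\subsection{Proof of Theorem~\ref{Thm:entropy}}\label{App:entropy}
We first reduce \eqref{M} to an estimate on the unit ball.

\begin{lemma}\label{Lem:ball}
Suppose that
\begin{equation}\label{ball}
\Big\|\sup_{\psi\in\cD_1}\Big|\sum_{j=1}^n\psi(z_j)\cdot(h_j-h_{j-1})\Big|\,\Big\|\le Y\|h_n\|
\end{equation}
for every dyadic martingale $h$ and every predictable sequence $(z_j)$ in $\mathbb B$.
Then $\cM(\cC)\le5Y$.
\end{lemma}
\begin{proof}
Let $g$ and $h$ be dyadic martingales, and let $g^*=\max_j|g_j|$.
Let $R_j$ be the least number in $\{0\}\cup\{2^a:a\in\mathbb Z\}$ that is at least $\max_{i<j}|g_i|$.
The sequence $(R_j)$ is predictable, and $R_j\le2g^*$.
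Terms with $R_j=0$ do not contribute to \eqref{M}.

For each power of two $R$, let $h^R$ be the martingale with increments $\mathbf 1_{R_j=R}(h_j-h_{j-1})$.
Let $Y_R$ be the supremum in \eqref{ball} for $h^R$ and $z_j=\mathbf 1_{R_j=R}\,g_{j-1}/R$.
Grouping the indices by the value of $R_j$, we get for every $\psi\in\cD$
\[
\sum_j\psi(g_{j-1})\cdot(h_j-h_{j-1})\le\sum_{R\le2g^*}R\,Y_R\le\frac4{\sqrt3}\,g^*\Big(\sum_RY_R^2\Big)^{1/2}.
\]
Moreover, $\sum_R\|Y_R\|^2\le Y^2\sum_R\|h_n^R\|^2\le Y^2\|h_n\|^2$.
The Cauchy--Schwarz inequality and \eqref{Doob} give $\cM(\cC)\le8Y/\sqrt3\le5Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:entropy}]
Put $\epsilon_a=2^{-a}L$.
For $a\ge1$, let $\pi_a\psi$ be a nearest center to $\psi\in\cD_1$ in a minimal $\epsilon_a$-cover.
Since $|\psi|\le L$ on $\mathbb B$, we may put $\pi_0\psi=0$.
Then
\[
\psi=\sum_{a\ge1}(\pi_a\psi-\pi_{a-1}\psi)
\]
uniformly on $\mathbb B$.
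As $\psi$ varies, the $a$th term ranges over a set $\mathcal L_a$ of at most $\cN(\epsilon_a)^2$ functions, each bounded by $3\epsilon_a$.

Apply Lemma~\ref{Lem:max} to the dyadic martingale with increments $\big(\chi(z_j)\cdot(h_j-h_{j-1})\big)_{\chi\in\mathcal L_a}$, and sum over $a$.
This proves \eqref{ball} with
\[
Y=\sum_{a\ge1}3e\,\epsilon_a\sqrt{1+2\log\cN(\epsilon_a)}\le24\int_0^L\sqrt{1+\log\cN(\epsilon)}\,d\epsilon .
\]
Lemma~\ref{Lem:ball} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:classes}}\label{App:classes}
By scaling, we may assume $L=1$.
We use the elementary fact that the $1$-Lipschitz functions on a fixed interval that vanish at $0$ have an $\epsilon$-cover with at most $\exp(C/\epsilon)$ elements, for $0<\epsilon\le1$.
Together with Theorem~\ref{Thm:entropy}, this proves (d).

\emph{Proof of (a).}
Here $\cD_1$ consists of linear maps of spectral norm at most $1$.
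So the supremum in \eqref{ball} is at most $\sqrt m$ times the Frobenius norm of $\sum_j(h_j-h_{j-1})\otimes z_j$.
The summands are orthogonal in $L^2$.
Hence \eqref{ball} holds with $Y=\sqrt m$, and Lemma~\ref{Lem:ball} applies.

\emph{Proof of (b).}
Put $\theta(y)=\phi'(|y|)y/|y|$, which is $1$-Lipschitz.
The conditions on $\phi'$ are invariant under $\phi'\mapsto\phi'(R\,\cdot)/R$.
Thus every element of $\cD_1$ has the form
\[
z\mapsto B^T\big[\theta(\eta+Bz)-\theta(\eta)\big]
\]
for some admissible $\phi$ and $B$ and some $\eta\in\R^m$.

If $|\eta|\le2$, this map depends in a Lipschitz way on the bounded parameter $(\eta,B)$ and on the restriction of $\phi'$ to $[0,3]$, measured in the supremum norm.

If $|\eta|>2$, put $\tau=1/|\eta|$, $\hat\eta=\tau\eta$, $b=\tau\phi'(|\eta|)$, and $\chi(t)=\phi'(|\eta|+t)-b\,(|\eta|+t)$.
Then $|b|\le1$, $\chi(0)=0$, and $\chi$ is $2$-Lipschitz on $[-1,1]$.
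For $|y|\le1$, we have
\[
\theta(\eta+y)-\theta(\eta)=by+\chi\!\left(\frac{2\hat\eta\cdot y+\tau|y|^2}{1+|\hat\eta+\tau y|}\right)\frac{\hat\eta+\tau y}{|\hat\eta+\tau y|},
\]
because the argument of $\chi$ equals $|\eta+y|-|\eta|$.
Since $|\hat\eta+\tau y|\ge\frac12$, the map again depends in a Lipschitz way on a bounded parameter $(b,\hat\eta,\tau,B)$ and on the function $\chi$.

The two cases give $\log\cN(\epsilon)\le C_m/\epsilon$, and Theorem~\ref{Thm:entropy} applies.

\emph{Proof of (c).}
We use the following property of o-minimal structures~\cite[Chapter~5]{vdD98}.
For a definable family of subsets of a Euclidean space, the number of its distinct intersections with a finite set $F$ is bounded by a fixed polynomial in the cardinality of $F$.

Derivatives of definable functions are definable.
So for each component $\iota\in\{1,\dots,m\}$, the sets $\{(z,t)\in\mathbb B\times\R:t<\psi_\iota(z)\}$ with $\psi\in\cD_1$ form a definable family, with parameters $(a,\xi,R)$.
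For $0<\delta\le1$, let $F$ be the product of a minimal $\delta$-net of $\mathbb B$ and $\delta\mathbb Z\cap[-1,1]$.
Suppose that two elements of $\cD_1$ give the same intersections with $F$ for all $\iota$.
Then they differ by at most $\sqrt m\,\delta$ on the net, and by at most $(\sqrt m+2)\delta$ on $\mathbb B$.
Thus $\cN(\epsilon)$ is bounded by a polynomial in $1/\epsilon$, and Theorem~\ref{Thm:entropy} applies.
\qed

\subsection{Proof of Theorem~\ref{Thm:infinite}}\label{App:infinite}
In this subsection, $c$ and $C$ denote positive absolute constants.
For $z_1,\dots,z_n\in\R^9$ and independent signs $\varepsilon_1,\dots,\varepsilon_n$, put
\[
\mathcal R(z_1,\dots,z_n)=\Ex_\varepsilon\max\Big\{\sum_{k=1}^n\varepsilon_kF(z_k)\;:\;F\colon\R^9\to\R\text{ is $1$-Lipschitz},\ F(0)=0\Big\}.
\]
The function $\mathcal R$ is nonnegative and continuous.

\begin{lemma}\label{Lem:walk}
Let $n=4^p$ with $p\ge1$, and let $X_0=0,X_1,\dots,X_n$ be a random walk in $\R^9$ with standard Gaussian increments.
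Then $\Ex\,\mathcal R(X_1,\dots,X_n)\ge cnp$.
\end{lemma}
\begin{proof}
We begin with a bound on near returns of the walk.
Let $\delta\ge1$ and $0<\theta\le\frac12$, and let $A$ be a set of at most $\delta$ consecutive times.
We claim that
\begin{equation}\label{return}
\mathbb P\big(|X_k-X_l|\le\theta\sqrt\delta\ \text{ for some }k\in A\text{ and }l\text{ with }\delta\le|k-l|<2\delta\big)\le C\theta^5 .
\end{equation}
Cover the relevant times by $C\theta^{-2}$ integer intervals of diameter at most $\theta^2\delta$.
Two of these intervals that contain such $k$ and $l$ are at least $\delta/2$ apart.
The increment of $X$ between their facing endpoints has density at most $C\delta^{-9/2}$.
It is independent of the oscillations $O'$ and $O''$ of $X$ on the two intervals.
By Doob's inequality in $L^9$, the ninth moments of $O'$ and $O''$ are at most $C(\theta\sqrt\delta)^9$.
So the event occurs for this pair with probability at most
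\[
C\delta^{-9/2}\,\Ex\big(\theta\sqrt\delta+O'+O''\big)^9\le C\theta^9 .
\]
There are $C\theta^{-4}$ pairs, which proves \eqref{return}.

For each $\ell\in\{4,4^2,\dots,4^p\}$, divide $\{1,\dots,n\}$ into blocks $I$ of length $\ell$.
Let $\vartheta(t)=\min(t,1/t)^{1/4}$ and $0<\eta\le\frac14$.
Call $I$ \emph{good} if
\[
|X_k-X_l|\ge\eta\sqrt{|k-l|}\;\vartheta(|k-l|/\ell)\qquad\text{for all }k\in I\text{ and }l\in\{0,\dots,n\}\setminus\{k\}.
\]
For each $\delta\in\{1,2,4,\dots\}$, cover $I$ by $\max(1,\ell/\delta)\le\vartheta(\delta/\ell)^{-4}$ sets $A$, and apply \eqref{return} with $\theta=2\eta\,\vartheta(\delta/\ell)$.
The probability that $I$ is not good is then at most $C\eta^5\sum_\delta\vartheta(\delta/\ell)\le C\eta^5$.
We fix $\eta$ so that this is at most $\frac12$.

Define the tent function $\tau_I(k)=\ell^{-1/2}\operatorname{dist}(k,\mathbb Z\setminus I)$.
With $t=|k-l|/\ell$, it satisfies
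\[
|\tau_I(k)-\tau_I(l)|\le\min\big(\sqrt\ell,\,|k-l|/\sqrt\ell\big)=\sqrt{|k-l|}\;\vartheta(t)^2 .
\]
The left-hand side vanishes unless $k$ or $l$ lies in $I$.
So for good $I$,
\[
|\tau_I(k)-\tau_I(l)|\le\eta^{-1}\vartheta(t)\,|X_k-X_l| .
\]
For each $\ell$, at most two blocks contain $k$ or $l$, and $\sum_\ell\vartheta(|k-l|/\ell)\le C$.
Let $\varsigma_I$ be the sign of $\sum_k\varepsilon_k\tau_I(k)$.
For a sufficiently small $c$, the formula
\[
F(X_k)=c\sum_{I\text{ good}}\varsigma_I\,\tau_I(k)
\]
defines a $1$-Lipschitz function on $\{X_0,\dots,X_n\}$ with $F(0)=0$.
It extends to $\R^9$ with the same Lipschitz constant.

Since $\sum_k\tau_I(k)^2\ge c\ell^2$, Khintchine's inequality gives $\Ex_\varepsilon|\sum_k\varepsilon_k\tau_I(k)|\ge c\ell$.
Whether a block is good does not depend on the signs.
Each of the $p$ block lengths therefore contributes at least $cn$ to $\Ex\,\mathcal R$.
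\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:infinite}]
It suffices to treat $m=10$.
We write $\xi=(z,y)\in\R^9\times\R$, and $e_{10}$ is the last unit vector.

We first realize Lipschitz functions as components of gradients.
Fix a smooth, compactly supported probability density $\varrho$ on $\R^9$.
For a $1$-Lipschitz $F$ with $F(0)=0$, put
\[
\tilde F(z,y)=\int_{\R^9}F(z-yw)\varrho(w)\,dw,\qquad \Psi_F(z,y)=y\,\tilde F(z,y).
\]
The first derivatives of $\tilde F$ are convolutions of the bounded function $F'$ with dilates of fixed smooth kernels.
Hence $|\tilde F'|\le C$ and $|\tilde F''|\le C/|y|$ for $y\ne0$.
It follows that $\Psi_F'=y\tilde F'+\tilde Fe_{10}$ is Lipschitz with an absolute constant $C'$, and that $\Psi_F'(z,0)=F(z)e_{10}$.
So the function
\[
\varphi_F(\xi)=\frac{L+\mu}4|\xi|^2+\frac{L-\mu}{2C'}\Psi_F(\xi)
\]
belongs to $\cC(\mu,L)$.
It satisfies $\varphi_F'(0)=0$ and $\varphi_F'(z,0)\cdot e_{10}=\frac{L-\mu}{2C'}F(z)$.

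We now build dyadic martingales $g$ and $h$ in $n=4^p$ rounds, given an integer $P$.
In round $k$, each of the first nine coordinates of $g$ makes $P$ steps of size $\pm P^{-1/2}$, while $h$ stays fixed.
Let $(\tilde X_k,0)$ be the resulting position of $g$.
The round ends with one step in which $g$ stays fixed and $h$ moves by $\varepsilon_ke_{10}$, where $\varepsilon_k$ is a new sign.
The final values of $g$ and $h$ have norms $3\sqrt n$ and $\sqrt n$.

Restricting the supremum in \eqref{M} to the functions $\varphi_F'$ gives
\[
3n\,\cM(\cC(\mu,L))\ge\frac{L-\mu}{2C'}\,\Ex\,\mathcal R(\tilde X_1,\dots,\tilde X_n).
\]
As $P\to\infty$, the vector $(\tilde X_k)$ converges in law to the Gaussian walk.
Since $\mathcal R$ is nonnegative and continuous, Lemma~\ref{Lem:walk} yields $\cM(\cC(\mu,L))\ge c(L-\mu)p$.
As $p$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
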